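\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\TOP}{\mathrm{TOP}}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\G}{\mathrm G}
\newcommand{\Or}{\mathrm O}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Odd}{\mathrm{Odd}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\hofiber}{\mathrm{hofiber}}
\newcommand{\cB}{\mathcal B}
\newcommand{\Bo}{\mathsf{Bo}}
\newcommand{\Bt}{\mathsf{Bt}}
\newcommand{\Bg}{\mathsf{Bg}}
\newcommand{\fE}{\mathsf E}
\newcommand{\fF}{\mathsf F}
\newcommand{\fK}{\mathsf K}
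\newcommand{\fL}{\mathsf L}
\newcommand{\fP}{\mathsf P}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title{Normal microbundles and functor calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A locally flat submanifold of a topological manifold has a normal microbundle if its codimension is large. Rourke and Sanderson showed in 1967 that it need not have one in general. We determine the dimensions in which existence is automatic: all locally flat embeddings of closed $n$-manifolds in codimension $k$ have normal microbundles if and only if $k\le 2$ or $n\le\min(k+3,\,2k-3)$. The two bounds come from the first and the second derivative of $V\mapsto B\TOP(V)$ in orthogonal calculus. For $k\ge6$ we also find the exact range in which $\RR^k$-bundles contain disk bundles.
\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a closed topological $n$-manifold, embedded as a locally flat submanifold in a manifold $Q$ of dimension $n+k$. A \emph{normal microbundle} for $M$ is a neighborhood of $M$ with the structure of an $\RR^k$-bundle whose zero section is $M$. (By \cite{Kister} this agrees with Milnor's definition.) The structure group is $\TOP(k)$, the group of homeomorphisms of $\RR^k$ fixing the origin.

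Milnor \cite{Milnor} proved that a normal microbundle exists after $Q$ has been multiplied by a Euclidean space of high dimension. The problem remained to say for which $n$ and $k$ this precaution is unnecessary. It is unnecessary for $k\le2$ \cite{Brown,KS2} and for $n+k=4$ \cite[\S9.3]{FQ}. A stable range was found by Haefliger and Wall \cite{HW} in the piecewise linear case, and Stern \cite{Stern} proved existence for $n\le k+3$ when $k\ge7$. In the other direction, Rourke and Sanderson \cite{RS1} embedded $S^{18}\times[0,1]$ in $S^{29}$ without a normal microbundle. Hirsch \cite{Hirsch68} found a $4$-sphere in a $7$-manifold without a normal disk bundle, and by \cite{Hatcher} it has no normal microbundle either. In both examples the submanifold has the homotopy type of $S^{2k-2}$. Our main result decides all pairs $(n,k)$.

\begin{thmA}
Let $n,k\ge1$. Every locally flat embedding of a closed $n$-manifold in an $(n+k)$-manifold has a normal microbundle if and only if
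\[ k\le2\qquad\text{or}\qquad n\le\min(k+3,\,2k-3). \]
\end{thmA}

So the first failure occurs at $n=4,6,8$ for $k=3,4,5$, and at $n=k+4$ for every $k\ge6$. The existence half follows quickly from known stability theorems. The contribution of this paper is the converse. The submanifolds in our examples are spheres for $k\le5$, and products $S^8\times(S^1)^{k-4}$ for $k\ge6$.

\medskip
The method comes from Reis and Weiss \cite{RW}. They study the functors
\[ \Bo(V)=B\Or(V),\qquad \Bt(V)=B\TOP(V),\qquad \Bg(V)=B\G(V) \]
of an inner product space $V$, where $\G(V)$ is the monoid of homotopy automorphisms of the unit sphere. Their idea is that a relation between characteristic classes of Euclidean bundles of one rank is a property of a derivative of $\Bt$, in the sense of orthogonal calculus \cite{Weiss95}. It can therefore be carried from one rank to another. The relation they had in mind, $e^2=p_{k/2}$ with rational coefficients, turned out to be false \cite{Dalian}. It is now known that the rational Pontryagin classes of $\RR^k$-bundles satisfy no relations when $k\ge6$ \cite{GRWind}; see also \cite{KK,KRW}. We apply the idea at the prime $2$, where there are relations which hold for Euclidean bundles and fail for neighborhoods of submanifolds.

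We find two such relations. One belongs to the second derivative and gives the bound $2k-3$. It is proved in rank $5$ by counting double points, and a structure map of the second derivative carries it to rank $4$. The other belongs to the first derivative and gives the bound $k+3$. It is proved in large ranks divisible by $4$ by a signature argument, and then carried to all ranks $k\ge4$.

\medskip
A companion problem asks when an $\RR^k$-bundle contains a closed disk bundle around its zero section. Browder \cite{Browder} showed that this can fail. Again the positive half of the following statement is classical (compare \cite{Stern}), and the point is that it is sharp.

\begin{thmB}
Let $k\ge6$. Every $\RR^k$-bundle over a finite complex of dimension at most $k+2$ contains a disk bundle. There is an $\RR^k$-bundle over the $(k+3)$-manifold $S^8\times(S^1)^{k-5}$ which contains none. Its zero section has no normal disk bundle at all.
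\end{thmB}

The closest earlier work known to us on the first derivative side is that of Weiss \cite{Weiss86}, who used the Whitehead space of a point to bound the Gromoll filtration of the Milnor spheres. The special case of proposition~\ref{prop-sign} in which $Y$ is a point is essentially a form of his result, and we do not claim it as new. That case bears on codimensions $k\ge8$ divisible by $4$. Playing the Galatius--Randal-Williams theorem against the signature theorem is an idea from \cite{Dalian}. Other borrowed constructions are credited where they occur.

\smallskip
\emph{Organisation.} Section~\ref{sec-easy} turns theorem A into a lifting problem and disposes of the existence half and of codimension $3$. Section~\ref{sec-calc} collects what we need about derivatives. Codimensions $4$ and $5$ are treated in section~\ref{sec-double}. The signature argument is in section~\ref{sec-sign}, and section~\ref{sec-change} completes the proof of theorem A. Theorem B is proved in section~\ref{sec-disk}.

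\section{Easy reductions}\label{sec-easy}
Symbols such as $\G/\G(k)$ denote homotopy fibers of maps between classifying spaces. Let $\cB(k)$ be the homotopy pullback of
\[ B\TOP\lra B\G\longleftarrow B\G(k). \]
A map to $\cB(k)$ consists of a stable Euclidean bundle, an $S^{k-1}$-fibration, and a stable fiber homotopy equivalence between them. In particular $\cB(0)=\G/\TOP$. There is a forgetful map $B\TOP(k)\to\cB(k)$. We call a map $x\colon X\to\cB(k)$ \emph{Euclidean} if it lifts, up to homotopy, to $B\TOP(k)$.

Given $x$ and a vector bundle $\eta$ of rank $l$ on $Y$, Whitney sum and fiberwise join give a map
\[ x\times\eta\colon X\times Y\lra\cB(k+l). \]
If $x$ is Euclidean, then so is $x\times\eta$.

\begin{thm}[Rourke--Sanderson \cite{RS2}]\label{thm-RS}
Let $M$ be a closed $n$-manifold, $k\ge3$ and $n+k\ge5$. Germs of $(n+k)$-manifolds containing $M$ as a locally flat submanifold, up to homeomorphism fixing $M$, correspond bijectively to homotopy classes of maps $M\to\cB(k)$. The total space of an $\RR^k$-bundle corresponds to the image of that bundle under the forgetful map.
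\end{thm}

In these dimensions, therefore, an embedding has a normal microbundle if and only if its classifying map is Euclidean. Let $F_k$ be the homotopy fiber of $B\TOP(k)\to\cB(k)$. Passing to homotopy fibers over $B\TOP$ shows that
\begin{equation}\label{eqn-F}
F_k\simeq\hofiber\big[\TOP/\TOP(k)\lra\G/\G(k)\big].
\end{equation}
It also shows that a composition $S^n\to\G/\G(k)\to\cB(k)$ is Euclidean if and only if the first map lifts to $\TOP/\TOP(k)$.

\begin{rem}\label{rem-facts}
We use the following known facts.

(a) For $k\ge3$ the pair $(\G/\G(k),\Or/\Or(k))$ is $(2k-3)$-connected, and
\[ \pi_6(\G/\G(4),\Or/\Or(4))\cong\ZZ/2. \]
This is due to Haefliger \cite{Haefliger}. The $i$-th homotopy group of the pair is his group of smooth knots $S^{i-1}\subset S^{i-1+k}$.

(b) Write
\[ R_i(k)=\pi_i(\TOP/\TOP(k),\Or/\Or(k))\cong\pi_i(\TOP/\Or,\TOP(k)/\Or(k)). \]
Then $R_i(k)=0$ for $i\le k+2$ if $k\ge5$ \cite[Essay V, \S5]{KS}, and $R_i(4)=0$ for $i\le4$ \cite[\S8.7]{FQ}. Also $R_i(3)=0$ for $i\le2$, because $\TOP(3)\simeq\Or(3)$ \cite{Hatcher} and $\TOP/\Or$ is $2$-connected.

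(c) The space $X_k=\TOP(k+1)/\TOP(k)$ contains $S^k=\Or(k+1)/\Or(k)$ as a retract, by evaluation on the last basis vector. There is an exact sequence
\begin{equation}\label{eqn-R}
R_{i+1}(k+1)\lra\pi_i(X_k,S^k)\lra R_i(k)\lra R_i(k+1).
\end{equation}
Hence $(X_k,S^k)$ is $(k+2)$-connected for $k\ge5$.
\end{rem}

\begin{prop}\label{prop-exist}
Let $k\ge3$. Every map to $\cB(k)$ from a CW-complex of dimension at most $c=\min(k+3,2k-3)$ is Euclidean. More precisely, $F_k$ is $(c-1)$-connected.
\end{prop}

\proof Consider $\Or/\Or(k)\to\TOP/\TOP(k)\to\G/\G(k)$. The first map is $(c-1)$-connected by (b), and the composition is $c$-connected by (a). So the second map is $c$-connected. Now use \eqref{eqn-F}. \qed

\medskip
Together with the results for $k\le2$ and $n+k=4$ quoted in the introduction, this proves the existence half of theorem A.

If a map $M\to\cB(k)$ is not Euclidean, then neither is its composition with the projection $M\times S^1\to M$. For the other half of theorem A it is therefore enough to find a non-Euclidean map from a closed $n$-manifold to $\cB(k)$ when
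\begin{equation}\label{eqn-list}
(n,k)=(4,3),\quad(6,4),\quad(8,5),\quad\text{or}\quad(k+4,k)\ \text{ with }k\ge6.
\end{equation}

Let $\gamma_i\colon S^{4i}\to\G/\TOP$ represent either generator of $\pi_{4i}(\G/\TOP)\cong\ZZ$. Its underlying stable bundle is fiber homotopy trivial, and the Hirzebruch class $\mathcal L_i$ of that bundle evaluates to $\pm8$. The stable bundle of $\gamma_1$ has nonzero Kirby--Siebenmann class \cite{KS}, so it is not a vector bundle. Since $\TOP(3)\simeq\Or(3)$, the map $\gamma_1\times\RR^3\colon S^4\to\cB(3)$ is not Euclidean. This settles the known case $(4,3)$.

\section{Orthogonal calculus}\label{sec-calc}
We recall some generalities from \cite{Weiss95}. Let $\fF$ be a continuous functor from finite dimensional inner product spaces to based spaces. It determines functors $\fF^{(i)}$, with $\fF^{(0)}=\fF$, and homotopy fiber sequences
\begin{equation}\label{eqn-der}
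\fF^{(i+1)}(V)\lra\fF^{(i)}(V)\stackrel{\sigma}{\lra}\Omega^i\fF^{(i)}(V\oplus\RR).
\end{equation}
These are natural in $\fF$, and $\fF\mapsto\fF^{(i)}$ preserves homotopy fiber sequences. The spaces $\fF^{(i)}(\RR^k)$ and the structure maps $\sigma$ form the $i$-th derivative spectrum. If $\fF$ is polynomial of degree $\le i$, then $\fF^{(i+1)}$ is contractible.

We have $\Bo^{(1)}(\RR^k)=S^k$, where $\sigma$ is the suspension map, and $\Bt^{(1)}(\RR^k)=X_k$. Note the forgetful maps
\[ \Bt^{(2)}(\RR^k)\lra X_k\lra\TOP/\TOP(k), \]
and their analogues for $\Bg$. As in \cite[\S3]{RW}, the transformation $\Bt\to\Bg$ is defined by letting homeomorphisms act on $V\smallsetminus0$.

We begin with two consequences of what is known about first derivatives.

\begin{prop}\label{prop-first}
\textup{(i)} For $k\ge3$ the map $\Or/\Or(k)\to\G/\G(k)$ is injective on $\pi_i$ for $i\le2k-2$.

\textup{(ii)} For all sufficiently large $k$, the group $\pi_{k+3}F_k$ has order at most $2$.
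\end{prop}

\proof (i) Put $\Phi(\fF)=\hofiber[\fF(\RR^k)\to\fF(\RR^\infty)]$. The first Taylor approximation $\Bo\to T_1\Bo$ induces on first derivatives the maps $S^j\to\Omega^\infty\Sigma^\infty S^j$, which are $(2j-1)$-connected. Induction over $j\ge k$ shows that $\Or/\Or(k)\to\Phi(T_1\Bo)$ is $(2k-1)$-connected. By remark~\ref{rem-facts}(a), the map $\Bo\to\Bg$ is an equivalence on first derivative spectra, so $\Phi(T_1\Bo)\simeq\Phi(T_1\Bg)$. Hence our $(2k-1)$-connected map factors through $\G/\G(k)$.

(ii) Let $k\ge7$. By remark~\ref{rem-facts}(a), the map $\Or/\Or(k)\to\G/\G(k)$ is onto on $\pi_{k+4}$ and injective on $\pi_{k+3}$. By \eqref{eqn-F}, it follows that $\pi_{k+3}F_k$ is a subgroup of $\pi_{k+3}(\TOP/\TOP(k))$ which injects into $R_{k+3}(k)$. By \eqref{eqn-R}, the last group is a quotient of $\pi_{k+3}(X_k,S^k)$.

Smoothing theory \cite[Essay V]{KS} identifies $\pi_{k+3}(X_k,S^k)$ with $\pi_1$ of the space of smooth concordances of $D^k$. For large $k$ this is $\pi_3\mathrm{Wh}^{\mathrm{Diff}}(*)$, by \cite{Igusa,WJR}. That group is $\ZZ/2$ by \cite{BW}. \qed

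\medskip
Now we come to second derivatives. Define $h$ as the composition
\[ h\colon\pi_8(\G/\G(5))\stackrel{\partial}{\lra}\pi_7\G(5)\lra\pi_7S^4\lra\ZZ, \]
where the second map is evaluation at a point and the third is the Hopf invariant. We also write $h$ for its restrictions along the forgetful maps. The next proposition is a $2$-local and unstable version of the rational calculation of the second derivative of $\Bg$ in \cite[\S3]{RW}. We use the same fiber sequence.

\begin{prop}\label{prop-second}
For $k\ge4$ there are isomorphisms
\[ \iota_k\colon\pi_{2k-2}\Bg^{(2)}(\RR^k)\otimes\ZZ_{(2)}\lra\ZZ_{(2)} \]
such that $\iota_{k+1}\circ\sigma_*=\iota_k$ and $h=2\iota_5$.
\end{prop}

\proof We use an observation which follows from two applications of \eqref{eqn-der}. Suppose that $\fF(\RR^m)$ is $c_m$-connected for $m\ge3$, where $c_{m+1}\ge c_m+2$. Then $\fF^{(2)}(\RR^m)$ is $c_m$-connected. The same holds $2$-locally for simply connected values.

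Let $\fK(V)=S^V$ be the one-point compactification. Let $\fE(V)\subset\Omega^VS^V$ consist of the maps of degree $\pm1$, with the identity as base point. Evaluation gives a natural homotopy fiber sequence
\begin{equation}\label{eqn-eval}
\fE(V)\lra\Omega\Bg(V\oplus\RR)\lra\fK(V).
\end{equation}
Let $\fP(V)$ be the value on $S^V$ of the second Goodwillie approximation to the identity functor \cite{Goodwillie}, so that
\[ \fP(V)\simeq\hofiber\big[\Omega^\infty\Sigma^\infty S^V\lra\Omega^\infty\Sigma^\infty(S^V\wedge S^V)_{h\Sigma_2}\big]. \]
This is polynomial of degree $\le2$. Its second layer is
\[ \fL(V)=\Omega^{\infty+1}\Sigma^\infty(S^V\wedge S^V)_{h\Sigma_2}, \]
and its second derivative spectrum is $\Sigma^{-1}\Sigma^\infty(\Or(2)/\Sigma_2)_+$. As $\Or(2)/\Sigma_2$ is a circle, we get
\[ \pi_{2m-1}\fP^{(2)}(\RR^m)\cong\pi_{2m-1}\fL^{(2)}(\RR^m)\cong\ZZ, \]
and $\sigma$ induces isomorphisms between these groups. The formula for $\fP$ also shows that $V\mapsto\Omega^V\fP(V)$ is polynomial of degree $\le1$, since $\Omega^V$ cancels one suspension by $V$ in each of the two terms.

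The Goodwillie tower of $S^m$ converges for $m\ge2$, and the $r$-th derivative of the identity is a wedge of $(r-1)!$ spheres of dimension $1-r$ \cite{Johnson,AM}. So the $r$-th layer is $r(m-1)$-connected. The homology of the third layer spectrum is a shift of the homology of $\Sigma_3$ with coefficients in a lattice of rank two, in which a $3$-cycle fixes no nonzero vector. It vanishes when $3$ is inverted. Therefore the homotopy fiber of $\fK(\RR^m)\to\fP(\RR^m)$ is $(3m-3)$-connected, and $2$-locally $(4m-4)$-connected.

Let $m\ge3$. By the observation, $\fK^{(2)}(\RR^m)\to\fP^{(2)}(\RR^m)$ is a $2$-local isomorphism on $\pi_{2m-1}$. Applying the observation to the homotopy fiber of $\fE(V)\to\Omega^V\fP(V)$, we see that $\fE^{(2)}(\RR^m)$ is $2$-locally $(3m-4)$-connected. Since $3m-4\ge2m-1$, the sequence \eqref{eqn-eval} gives $2$-local isomorphisms
\[ \pi_{2m}\Bg^{(2)}(\RR^{m+1})\lra\pi_{2m-1}\fK^{(2)}(\RR^m)\lra\pi_{2m-1}\fP^{(2)}(\RR^m)\cong\ZZ. \]
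They commute with $\sigma$, and we take them as the definition of $\iota_{m+1}$.

Finally let $m=4$. Since $\fL(\RR^j)$ is $(2j-2)$-connected, \eqref{eqn-der} shows that $\pi_7\fL^{(2)}(\RR^4)\to\pi_7\fL(\RR^4)$ is onto. The image of $\pi_7\fL(\RR^4)$ in $\pi_7\fP(\RR^4)=\pi_7S^4$ is the kernel of stabilization. This is generated by the Whitehead square, whose Hopf invariant is $\pm2$. So $h=2\iota_5$ for a suitable choice of sign. \qed

\medskip
Call a homotopy class in $\TOP/\TOP(k)$ or $\G/\G(k)$ \emph{linear} if it comes from $\Or/\Or(k)$.

\begin{lem}\label{lem-gen}
Every element of $\pi_6(\TOP/\TOP(4))$ is the sum of a linear element and an element coming from $\pi_6\Bt^{(2)}(\RR^4)$.
\end{lem}

\proof Let $z$ be the element. Compare the fiber sequences
\[ S^4\to\Or/\Or(4)\to\Or/\Or(5),\qquad X_4\to\TOP/\TOP(4)\to\TOP/\TOP(5). \]
Since $R_6(5)=0$, the image of $z$ in $\pi_6(\TOP/\TOP(5))$ comes from some $y\in\pi_6(\Or/\Or(5))$. The boundary of $y$ in $\pi_5S^4$ dies in $\pi_5X_4$. It is therefore zero, $S^4$ being a retract of $X_4$, and so $y$ lifts to $\pi_6(\Or/\Or(4))$. After subtracting a lift we may assume that $z$ comes from some $z_1\in\pi_6X_4$.

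By remark~\ref{rem-facts}(c), the element $\sigma_*z_1\in\pi_7X_5$ comes from $\pi_7S^5$. The suspension $\pi_6S^4\to\pi_7S^5$ is onto. After another linear correction we may thus assume $\sigma_*z_1=0$. Then $z_1$ lifts to $\pi_6\Bt^{(2)}(\RR^4)$ by \eqref{eqn-der}. \qed

\section{Double points and the second derivative}\label{sec-double}
\begin{prop}\label{prop-four}
The homomorphism $h\colon\pi_8(\TOP/\TOP(5))\to\ZZ$ takes values in $4\ZZ$.
\end{prop}

Before proving this we deduce the cases $(8,5)$ and $(6,4)$ of \eqref{eqn-list}.

\begin{cor}\label{cor-low}
For $k=4$ and $k=5$, the map $\TOP/\TOP(k)\to\G/\G(k)$ is not onto on $\pi_{2k-2}$. Hence there is a non-Euclidean map $S^{2k-2}\to\cB(k)$.
\end{cor}

\proof By proposition~\ref{prop-second}, some element of $\pi_8(\G/\G(5))$ has $h\equiv2\bmod4$. By proposition~\ref{prop-four} it does not lift. This proves the case $k=5$.

The same two propositions show that $\iota_5$ is even on the image of $\pi_8\Bt^{(2)}(\RR^5)$. Since $\sigma$ commutes with $\Bt\to\Bg$, it follows that $\iota_4$ is even on the image of $\pi_6\Bt^{(2)}(\RR^4)$. So every homomorphism from $\pi_6\Bg^{(2)}(\RR^4)$ to $\ZZ/2$ vanishes on that image. By lemma~\ref{lem-gen}, the homomorphism
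\[ \pi_6(\G/\G(4))\lra\pi_6(\G/\G(4),\Or/\Or(4))\cong\ZZ/2 \]
therefore vanishes on the image of $\pi_6(\TOP/\TOP(4))$. But it is onto, by proposition~\ref{prop-first}(i) with $i=5$. \qed

\medskip
The proof of proposition~\ref{prop-four} exploits the fact that the spherical fibration of a Euclidean bundle has an antipodal involution. It combines three standard devices: deleted products \cite{HH}, the framed bordism invariant of an odd map \cite{BS}, and the description of Hopf invariants by double points \cite{KoS}.

Let $\Odd(N)$ be the space of maps $\mu\colon S^{N-1}\to S^{N-1}$ with $\mu(-x)=-\mu(x)$, based at the identity. We stabilize by joining with identity maps. Define
\[ q\colon\TOP(N)\lra\Odd(N),\qquad q(f)(x)=\frac{f(x)-f(-x)}{|f(x)-f(-x)|}. \]
This extends the inclusion of $\Or(N)$. It commutes with stabilization up to homotopy, since the radius of the sphere on which $f$ is evaluated can be varied. Normalizing $f(x)-f(-tx)$ for $0\le t\le1$ gives a homotopy, not through odd maps, from $q(f)$ to the usual image of $f$ in $\G(N)$.

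Let $T$ be the tangent bundle of $\RR P^{N-1}$. By stereographic projection from $x$, an odd map $\mu$ is the same as a section of the fiberwise one-point compactification of $T$. The identity is the section at infinity, and the zeros are the points $\pm x$ with $\mu(x)=-x$. A generic compactly supported family of odd maps parametrized by $\RR^i$ therefore has a closed manifold of zeros
\[ Z\subset\RR^i\times\RR P^{N-1}, \]
whose normal bundle is identified with $T$. Thus $Z$ is stably framed of dimension $i$, and we obtain a homomorphism to framed bordism,
\[ \beta\colon\pi_i\Odd(N)\lra\Omega^{\fr}_i(\RR P^{N-1}). \]
Stabilization changes neither $Z$ nor its stable framing. The same construction applies to relative homotopy groups.

\proof[Proof of proposition~\ref{prop-four}]
Let $f\in\pi_7\TOP(5)$ be stably trivial, and put $\mu=q_*f$. We must show that the class $\alpha\in\pi_7S^4$ obtained by evaluating $\mu$ at a point has Hopf invariant divisible by $4$.

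\emph{Step 1: we may assume $\beta(\mu)=0$.} For large $N$, the class $\beta(\mu)$ is the boundary of an element of $\Omega_8^{\fr}(\RR P^{N-1},\RR P^4)$. The homomorphism
\[ \pi_iS^j\cong\pi_i(\SO(j+1),\SO(j))\stackrel{\beta}{\lra}\Omega_i^{\fr}(\RR P^j,\RR P^{j-1})\cong\pi^s_{i-j} \]
takes a family of matrices $A_s$ to the framed manifold $\{s\mid A_se=-e\}$, where $e$ is the last basis vector. Up to sign it is therefore the stabilization homomorphism. It is bijective for $i\le8$ and $j\ge5$. By the five lemma,
\[ \beta\colon\pi_8(\SO(N),\SO(5))\lra\Omega_8^{\fr}(\RR P^{N-1},\RR P^4) \]
is onto. So we can kill $\beta(\mu)$ by subtracting from $\mu$ the boundary of an element of $\pi_8(\SO(N),\SO(5))$. That group is finite, so the Hopf invariant does not change.

\emph{Step 2: a double point manifold.} Now $Z\subset\RR^7\times\RR P^4$ bounds a compact stably framed $8$-manifold $W$ over $\RR P^4$. The framing gives a stable isomorphism $TW\oplus T\cong\RR^8\oplus T$ which extends the actual isomorphism given along $Z$. These bundles have rank $12$, so the isomorphism destabilizes relative to $Z$. By the Smale--Hirsch theorem \cite{Hirsch59}, the embedding of $Z$ extends to a self-transverse immersion
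\[ W\looparrowright[0,\infty)\times\RR^7\times\RR P^4 \]
whose normal bundle is identified with $T$, compatibly with the identification along $Z$.

Let $D$ be the closed $4$-manifold of unordered pairs of distinct points of $W$ with the same image. It maps to $\RR P^4$. Let $L_t$ be the pullback to $D$ of the tautological line bundle. Let $L_a$ be the line bundle associated with the double cover by ordered pairs. Write $t$ and $a$ for their first Stiefel--Whitney classes. The normal bundle of $D$ in the ambient manifold is the sum of the normal bundles of the two sheets, which is $T\oplus(T\otimes L_a)$. Since $T\oplus\RR\cong5L_t$, the tangent bundle of $D$ is stably equivalent to $L_a-5L_t\otimes L_a$. With $b=a+t$ we get
\[ w(D)=(1+a)(1+b)^{-5}=(1+a)(1+b)^3. \]
Lemma~\ref{lem-Wu} below shows that $t^4[D]=0$. In other words, the map $D\to\RR P^4$ has even degree.

\emph{Step 3: the Hopf invariant.} Take the fibers over a generic point $y\in\RR P^4$. Then $Z_y\subset\RR^7$ is a framed $3$-manifold representing $\alpha$. It bounds the framed immersed $4$-manifold $W_y$ in $[0,\infty)\times\RR^7$, whose set of double points is $D_y$. Up to sign, the Hopf invariant of $\alpha$ is the linking number of $Z_y$ with its push-off along the framing. This is the intersection number of $W_y$ with its push-off. Each double point contributes two intersection points, and they have the same sign because $W_y$ has even dimension. By step 2 the number of double points is even. So the Hopf invariant is divisible by $4$. \qed

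\begin{lem}\label{lem-Wu}
Let $D$ be a closed smooth $4$-manifold with $w(D)=(1+a)(1+b)^3$, where $a,b\in H^1(D;\ZZ/2)$. Then $t=a+b$ satisfies $t^4=0$.
\end{lem}

\proof We have $w_1=t$, $w_2=bt$ and $w_4=ab^3$. The Wu classes are $v_1=t$ and $v_2=bt+t^2$. From $b^4=\mathrm{Sq}^1(b^3)=tb^3$ we get $w_4=0$. From
\[ b^4=\mathrm{Sq}^2(b^2)=tb^3+t^2b^2 \]
we then get $t^2b^2=0$. Finally $0=w_4=v_2^2=b^2t^2+t^4=t^4$. \qed

\section{Signatures and smoothing theory}\label{sec-sign}
The signature of a closed oriented smooth manifold with four independent vector fields is divisible by $16$; see \cite{AD}. The next proposition is a topological counterpart for the bundles that concern us.

\begin{prop}\label{prop-sign}
Let $i\ge2$. Let $Y$ be a closed connected oriented smooth manifold, of dimension divisible by $4$ and of odd signature. Suppose that $d=\dim Y+4i-4$ is at least $8$. Then the stable bundle $\gamma_i\times TY\colon S^{4i}\times Y\to B\TOP$ does not lift to $B\TOP(d)$.
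\end{prop}

We quote two theorems. Let $N$ be a compact connected smooth manifold of even dimension $d\ge8$, with nonempty boundary.

\smallskip
\emph{Smoothing theory} \cite[Essay V]{KS}. The space of smooth structures on the topological manifold $N$, standard near $\partial N$, is weakly equivalent to the space of vector bundle structures on its tangent microbundle, standard near $\partial N$. The equivalence takes a smooth structure to its tangent bundle.

\smallskip
\emph{Stable moduli spaces} \cite[Theorem 1.5]{GRW}. Let $\theta$ be a vector bundle of rank $d$ on a space $Y$. A $\theta$-structure on $N$ is a bundle map $TN\to\theta$. Fix one for which $N\to Y$ is $d/2$-connected. Form the $\theta$-manifold $N_g$ by attaching to $N$, one after another, $g$ copies of the cobordism $([0,1]\times\partial N)\#(S^{d/2}\times S^{d/2})$, with the standard $\theta$-structure on the new handles. Let $\mathcal M_g$ be the component of $N_g$ in the classifying space for smooth bundles with fiberwise $\theta$-structure and trivialized boundary. Then the Pontryagin--Thom map
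\[ \mathrm{hocolim}_g\,\mathcal M_g\lra\Omega^\infty(Y^{-\theta}) \]
is a homology isomorphism onto a path component. Here $Y^{-\theta}$ is the Thom spectrum.

\proof[Proof of proposition~\ref{prop-sign}]
Suppose that there is a lift. We shall construct a bundle of closed oriented topological $d$-manifolds over a closed stably parallelizable $4$-manifold, whose total space has signature $\pm8\,\mathrm{sign}(Y)$. This contradicts lemma~\ref{lem-Meyer} below.

Put $\theta=TY\oplus\RR^{4i-4}$ and $N=D^{4i-4}\times Y$, with the tautological $\theta$-structure. Since $\TOP/\TOP(d)$ is $(d-1)$-connected, we may assume that the lift agrees with $\theta$ over $*\times Y$. It is then given by a clutching automorphism $\varphi$ of the Euclidean bundle $\theta$, pulled back to
\[ S^{4i-1}\times Y=\partial(D^4\times N)=(S^3\times N)\cup(D^4\times\partial N). \]
We may take $\varphi$ to be the identity outside the product of $Y$ with a small disk, and in particular near $D^4\times\partial N$. Stably, $\varphi$ is homotopic to the product of the clutching function of $\gamma_i$ with the identity of $\theta$.

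\emph{Step 1: a smooth bundle over $S^3$.} Transport the vector bundle structure on the vertical tangent microbundle of $S^3\times N$ along $\varphi$. By smoothing theory, the result is realized by a smooth bundle $E\to S^3$ whose underlying topological bundle is $S^3\times N$, and which is standard near the boundary and over the base point. By construction $E$ has a fiberwise $\theta$-structure covering the projection to $Y$. As a map of microbundles, it differs from the tautological one by $\varphi^{\pm1}$, up to homotopy. We have thus defined a map $S^3\to\mathcal M_0$.

\emph{Step 2: filling it in.} The image of this map in $\pi_3(Y^{-\theta})$ is the bordism class of the closed manifold $E\cup(D^4\times\partial N)$ with its stable $\theta$-structure. The Pontryagin--Thom collapse depends only on the underlying topological manifold and stable microbundle map. Topologically we have the product of $Y$ with the sphere $S^{4i-1}$, whose bounding stable framing has been twisted by the clutching function of $\pm\gamma_i$. So the class is the product of $[Y,\id]$ with the image of that clutching function in $\pi_{4i-1}\G=\pi^s_{4i-1}$. This image is zero, because $\gamma_i$ is fiber homotopy trivial.

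A homology isomorphism is an isomorphism on framed bordism. Hence, for some $g$, the map $S^3\to\mathcal M_g$ extends over a compact connected stably framed $4$-manifold $P$ whose boundary is $S^3$ with the bounding framing. This gives a smooth $N_g$-bundle over $P$ with fiberwise $\theta$-structure and trivialized boundary.

Over $\partial P$ the bundle is topologically trivialized. We extend it by $D^4\times N_g$ to a topological bundle over the closed stably parallelizable manifold $\widehat P=P\cup D^4$. Then we close up the fibers by gluing on a second copy $\widehat P\times N_g$ along $\widehat P\times\partial N_g$. Call the result $\widehat E\to\widehat P$.

\emph{Step 3: the signature.} The closed manifold $\widehat E$ contains $D^4\times N=D^{4i}\times Y$. Both this piece and its closed complement have maps to $Y$, covered by stable isomorphisms from the vertical tangent microbundle to $\theta$. Along the common boundary $S^{4i-1}\times Y$ the maps to $Y$ agree, and the isomorphisms differ by $\varphi^{\pm1}$.

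Since $\widehat P$ is stably parallelizable, the stable tangent microbundle of $\widehat E$ is therefore the pullback of $(\pm\gamma_i)\times TY$ along a map $\widehat E\to S^{4i}\times Y$ of degree one. The signature theorem for topological manifolds gives
\[ \mathrm{sign}(\widehat E)=\big\langle\mathcal L(\pm\gamma_i)\times\mathcal L(TY),[S^{4i}\times Y]\big\rangle=\pm8\,\mathrm{sign}(Y), \]
as required. \qed

\begin{lem}\label{lem-Meyer}
Let $E\to P$ be an oriented bundle of closed topological manifolds of dimension divisible by $4$, over a closed connected stably parallelizable smooth $4$-manifold. Then $\mathrm{sign}(E)$ is divisible by $16$.
\end{lem}

\proof The middle real cohomology of the fibers is a flat vector bundle $H$ on $P$ with a nondegenerate symmetric form. Split it into definite subbundles $H^+\oplus H^-$. By Meyer \cite{Meyer}, the signature of $E$ is the signature of $P$ with coefficients in $H$, and this equals
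\[ \Big\langle\mathcal L(P)\cdot\sum_j2^j\,\mathrm{ch}_j\big((H^+-H^-)\otimes\CC\big),[P]\Big\rangle=4\,\big\langle p_1(H^+)-p_1(H^-),[P]\big\rangle. \]
Since $H$ is flat, $p_1(H^+)+p_1(H^-)$ is rationally zero. So the signature is $8\langle p_1(H^+),[P]\rangle$. The reduction of $p_1(H^+)$ modulo $2$ is $w_2(H^+)^2$, which vanishes because $P$ is spin. \qed

\section{Change of codimension}\label{sec-change}
Proposition~\ref{prop-sign} concerns only ranks divisible by $4$. We now remove that restriction. The reason to expect this is that adding a vector bundle acts on the first layer of a Taylor tower as multiplication by its Euler class; compare \cite[\S\S4--5]{RW}. We need only the lowest homotopy group of the layer, and there the product formula can be checked directly.

Write $\gamma=\gamma_2\colon S^8\to\G/\TOP$. Let $\lambda_l$ be the product of $l$ M\"obius line bundles, over $(S^1)^l$. Note that $w_l(\lambda_l)\ne0$.

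\begin{prop}\label{prop-change}
Let $\eta$ be a vector bundle of rank $l\ge0$ on a finite complex $Y$, with $w_l(\eta)\ne0$. Then
\[ \gamma\times(\eta\oplus\RR^4)\colon S^8\times Y\lra\cB(l+4) \]
is not Euclidean.
\end{prop}

\proof If the map is Euclidean for $\eta$, then it is Euclidean for $\eta\times\lambda_r$, which again satisfies the hypothesis. So we may assume that $l$ is a large multiple of $4$. Put $k=l+4$.

By propositions~\ref{prop-exist} and~\ref{prop-first}(ii), the space $F_k$ is $(k+2)$-connected and $A=\pi_{k+3}F_k$ has order at most $2$. The primary obstruction to being Euclidean is thus a class
\[ o\in H^{k+4}(\cB(k);A) \]
with untwisted coefficients. On a complex of dimension $k+4$ it is the only obstruction. Pull $o$ back to $S^8\times B\Or(l)$, using the universal bundle in place of $\eta$. It vanishes on $*\times B\Or(l)$. So it has the form $u\times c$, where $u$ generates $H^8(S^8;\ZZ)$ and
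\[ c\in H^l(B\Or(l);A). \]
It suffices to show that $A=\ZZ/2$ and $c=w_l$.

First take the tangent bundle of $\CC P^{l/2}$. That manifold has signature $1$, so the resulting map $S^8\times\CC P^{l/2}\to\cB(k)$ is not Euclidean, by proposition~\ref{prop-sign}. Its source has dimension $k+4$. Therefore $c\ne0$, and in particular $A=\ZZ/2$.

Next take the bundle $(\lambda_1\oplus\RR)\times\zeta$ on $S^1\times B\Or(l-2)$, where $\zeta$ is universal. The resulting map to $\cB(k)$ is $x\times\zeta$, where
\[ x=\gamma\times(\lambda_1\oplus\RR^5)\colon S^8\times S^1\lra\cB(6). \]
By proposition~\ref{prop-exist}, every map from a $9$-complex to $\cB(6)$ is Euclidean. Hence $c$ vanishes on $S^1\times B\Or(l-2)$.

Regard $c$ as a symmetric polynomial of degree $l$ in $t_1,\dots,t_l$ over $\ZZ/2$, and let $c'$ be obtained by setting $t_l=0$. We have just shown that $t_1^2$ divides $c'$. By symmetry $(t_1\cdots t_{l-1})^2$ divides $c'$. Since $2l-2>l$, this forces $c'=0$. So $c$ is divisible by $t_1\cdots t_l=w_l$, and being nonzero it equals $w_l$. \qed

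\proof[Proof of theorem A]
It remains to treat the last case of \eqref{eqn-list}; the others were settled in section~\ref{sec-easy} and corollary~\ref{cor-low}. Proposition~\ref{prop-change} with $\eta=\lambda_{k-4}$ gives a non-Euclidean map to $\cB(k)$ from the $(k+4)$-manifold $S^8\times(S^1)^{k-4}$. \qed

\begin{rem}
For $k\ge4$ the examples are piecewise linear. Indeed, PL block bundles of rank $k\ge3$ are classified by the analogue of $\cB(k)$ with $B\PL$ in place of $B\TOP$; see \cite{RS2}. The examples of corollary~\ref{cor-low} factor through $\G/\G(k)$, and $\gamma$ lifts to $\G/\PL$. So we obtain PL submanifolds of PL manifolds which do not even have a topological normal microbundle.
\end{rem}

\section{Disk bundles}\label{sec-disk}
Let $\TOP(S^{k-1})$ be the homeomorphism group of the sphere, which maps to $\TOP(k)$ by the open cone construction. By the Alexander trick, an $\RR^k$-bundle contains a disk bundle around its zero section if and only if it is isomorphic to the fiberwise open cone on a bundle $S$ of $(k-1)$-spheres.

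\begin{rem}\label{rem-split}
Suppose that $\xi$ is the open cone on $S$, and that $S$ has a section $s$. Then $\xi\cong\xi'\oplus\RR$, where $\xi'$ is the vertical tangent microbundle of $S$ along $s$. To see this, move the zero section of $\xi$ radially to $s$, and compare the vertical tangent microbundles of $\xi$ along the two sections. The section of the spherical fibration determined by the summand $\RR$ is homotopic to $s$.

In the universal case this says that the composition $\TOP(k-1)\to\TOP(S^{k-1})\to\TOP(k)$ induces the usual stabilization map of classifying spaces. Here $\TOP(k-1)$ is identified, up to homotopy, with the stabilizer of a point. So there is a homotopy fiber sequence
\[ S^{k-1}\lra X_{k-1}\lra\TOP(k)/\TOP(S^{k-1}). \]
\end{rem}

\proof[Proof of theorem B]
Let $k\ge6$. By remarks~\ref{rem-split} and~\ref{rem-facts}(c), the space $\TOP(k)/\TOP(S^{k-1})$ is $(k+1)$-connected. This proves the first statement.

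For the others, let $M=S^8\times(S^1)^{k-5}$ and
\[ x'=\gamma\times(\lambda_{k-5}\oplus\RR^4)\colon M\to\cB(k-1),\qquad x=x'\times\RR\colon M\to\cB(k). \]
As $\dim M=k+3$, proposition~\ref{prop-exist} shows that $x$ lifts to an $\RR^k$-bundle. By theorem~\ref{thm-RS}, every normal microbundle of its zero section is again a lift of $x$. So it is enough to show that no lift $\xi$ of $x$ contains a disk bundle.

Suppose that one does. Then so does $\xi\times\lambda_2$, and we may therefore assume $k\ge8$. Write $\xi$ as the open cone on $S$. The spherical fibration of $x$ has the section given by the last summand $\RR$. It is fiber homotopy equivalent to $S$, so $S$ has a corresponding section $s$. By remark~\ref{rem-split} we get $\xi\cong\xi'\oplus\RR$.

Now $x'$ and $\xi'$ define two lifts of $x$ to $\cB(k-1)$, which determine homotopic sections of the spherical fibration of $x$. The homotopy fiber of $\cB(k-1)\to\cB(k)$ is $\G(k)/\G(k-1)$. On fibers, the passage from lifts to sections is the evaluation
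\[ \G(k)/\G(k-1)\lra S^{k-1}. \]
This is left inverse to the inclusion of $S^{k-1}$, which is $(2k-5)$-connected by remark~\ref{rem-facts}(a). So it is $(2k-4)$-connected. Since $\dim M=k+3<2k-4$, the two lifts are homotopic. Thus $x'$ is Euclidean, contrary to proposition~\ref{prop-change}. \qed

\begin{rem}
With theorem A it follows, for $k\ge6$, that normal \emph{disk} bundles always exist precisely when $n\le k+2$. We have not determined the corresponding range for $k=4$ or $k=5$.
\end{rem}

\end{document}
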